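\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Lsc}{\mathrm{Lsc}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Cones of traces arising from separable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cones of lower semicontinuous extended-valued traces on separable C*-algebras are exactly the metrizable extended Choquet cones, and that each of them comes from a nuclear C*-algebra. Moodie and Robert realized such cones by AF C*-algebras under two further hypotheses. As a special case of our theorem, every second countable, locally compact, sober space is the primitive spectrum of a separable nuclear C*-algebra, which answers a question of Kirchberg and R{\o}rdam. Metrizability cannot be omitted: we construct a projective limit of finite powers of $[0,\infty]$ that is not the cone of traces of any C*-algebra.
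\end{abstract}

\maketitle

\section{Introduction}
The tracial states of a separable unital C*-algebra form a metrizable Choquet simplex, and every such simplex occurs (\cite{LL,blackadar}). For a non-simple C*-algebra $A$, much more information is carried by the cone $T(A)$ of all lower semicontinuous traces $A_+\to[0,\infty]$. This cone contains the densely finite traces of every ideal of $A$, and its idempotents recover the lattice of closed two-sided ideals. In this paper we determine which topological cones occur as $T(A)$ with $A$ separable.

Elliott, Robert, and Santiago found several necessary conditions in \cite{ERS}: $T(A)$ is compact, Hausdorff, and locally convex, its algebraic order is a lattice order, and addition distributes over the lattice operations. Moodie and Robert \cite{MR} named the cones with these properties \emph{extended Choquet cones}. They proved that a metrizable extended Choquet cone $C$ comes from an AF C*-algebra if and only if
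\begin{enumerate}[(a)]
\item its idempotents form an algebraic lattice in the opposite order, and
\item $\{x\in C:x\leq w\}$ is connected for every idempotent $w$.
\end{enumerate}
Condition (a) fails for the traces of $C([0,1])$, and (b) fails for those of $\mathcal O_2$. We show that neither condition is needed once we allow nuclear C*-algebras.

Let $\D$ be the cone of non-increasing, right continuous functions $(0,\infty)\to[0,\infty]$ that vanish on $[1,\infty)$. It plays for us the role that $[0,\infty]$ plays in the AF case.

\begin{theorem}\label{main}
For a topological cone $C$, the following conditions are equivalent:
\begin{enumerate}[\rm (i)]
\item $C\cong T(A)$ for a separable C*-algebra $A$.
\item $C\cong T(A)$ for a separable nuclear C*-algebra of the form $A=B\rtimes\Z$, where $B$ is the inductive limit of a sequence of C*-algebras $C_0((0,1],F_n)$ with $F_n$ finite dimensional.
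\item $C$ is isomorphic to the cone of fixed points of an automorphism of the limit of a fine projective sequence of finite powers of $\D$ (see Definition \ref{deffine}).
\item $C$ is a metrizable extended Choquet cone.
\end{enumerate}
\end{theorem}

According to the recent preprint \cite{openai}, the cone $T(A)$ classifies the C*-algebras $A\otimes\mathcal W\otimes\cK$, where $A$ is separable and nuclear and $\mathcal W$ is the Razak--Jacelon algebra. Theorem \ref{main} gives the range of this invariant. Our proofs do not use \cite{openai}.

Most of the work goes into (iv)$\Rightarrow$(iii). Without (a) there may be too few continuous linear maps from $C$ to $[0,\infty]$, but we show that there are always enough maps to $\D$. Without (b) the cone may be disconnected, so it need not be a projective limit of connected building blocks. We therefore enlarge $C$ by a dilation parameter $r\in(0,1]$, write the enlarged cone as a projective limit, and recover $C$ as the fixed points of $r\mapsto r^2$. The device of adding an ordered parameter and then removing it by a crossed product is borrowed from Kirchberg and R{\o}rdam \cite{KR}, who used it to decompose a given $\mathcal O_2$-absorbing C*-algebra. Along the way we answer a question of Robert \cite{robert} on the dual of $T(A)$ for all separable $A$ (Theorem \ref{reflexive}). Special cases of that answer were obtained in \cite{MR} and by Cantier \cite{cantier}.

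The cones in which every element is idempotent lead to an older problem. The primitive spectrum of a separable C*-algebra is a second countable, locally compact, sober $T_0$ space (\cite[Chapter 3]{dixmier}). Such spaces are called Dini spaces, and it was asked in \cite[Question 1.1]{KR} whether all of them occur; see also \cite[Problem LXXI]{STW}. Bratteli and Elliott \cite{BE} realized those with a basis of compact open sets, and the coherent case was announced by Ioffe and Kirchberg \cite{kirchberg}. Harnisch and Kirchberg \cite{HK}, building on \cite{KR}, characterized the spectra of separable nuclear C*-algebras as the Dini spaces that receive a pseudo-open, pseudo-epimorphic map from a locally compact Polish space. Theorem \ref{main} shows that no such additional condition is required.

\begin{corollary}\label{dini}
Every Dini space is homeomorphic to the primitive spectrum of a separable nuclear C*-algebra.
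\end{corollary}

One might hope to delete the words ``separable'' and ``metrizable'' from (i) and (iv). This is impossible, even for cones satisfying (a) and (b).

\begin{theorem}\label{counter}
There is a projective limit of cones of the form $[0,\infty]^n$, of weight $\aleph_2$, that is not isomorphic to $T(A)$ for any C*-algebra $A$.
\end{theorem}

In particular, the AF realization stated without a size restriction in the 2020 preprint version of \cite{MR} needs one; the published version concerns metrizable cones. We do not settle the case of weight $\aleph_1$.

Section \ref{seccones} contains separation theorems for extended Choquet cones. In Section \ref{secfunctions} we use them to construct and decompose linear functions. Section \ref{seclimits} proves (iv)$\Rightarrow$(iii). In Section \ref{secproof} we build the C*-algebras and deduce Theorem \ref{main} and Corollary \ref{dini}. Theorem \ref{counter} is proved in Section \ref{secnonmetr}.

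\section{Extended Choquet cones}\label{seccones}

\subsection{Conventions}
We follow the terminology of \cite{MR}. A \emph{cone} is an abelian monoid with a biadditive action of the multiplicative group $(0,\infty)$. In a topological cone both operations are jointly continuous. We write $x\leq y$ if $y=x+z$ for some $z$. A map is \emph{linear} if it is additive, homogeneous, and preserves $0$. Replacing additivity by sub- or superadditivity gives \emph{sublinear} and \emph{superlinear} maps. A \emph{linear function} is a linear map to $[0,\infty]$, and an isomorphism is a linear homeomorphism. We abbreviate upper and lower semicontinuous to usc and lsc.

Terms with coefficient $0$ are omitted from sums; in particular $0\cdot\infty=0$. For $\alpha\in\R_+^k$, the function $\ip{\alpha}{z}=\sum_j\alpha_jz_j$ is then continuous on $[0,\infty]^k$.

\begin{definition}[\cite{MR}]
An extended Choquet cone is a compact Hausdorff topological cone, with a basis of open convex sets, in which $\leq$ is a lattice order and addition distributes over $\vee$ and $\wedge$.
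\end{definition}

In Sections \ref{seccones}--\ref{seclimits}, $C$ is an extended Choquet cone. We use the following elementary facts; see \cite[Section 2]{MR}. The order is closed, and monotone nets converge to their suprema or infima. Hence $C$ is a complete lattice, and addition distributes over all non-empty suprema and infima. The map $\s(x)=\lim_n x/n$ is linear, $x+\s(x)=x$, and
\[
x+y\leq x+z\implies y\leq z+\s(x).
\]
If $x+z=x'$, put $x'-x=z+\s(x)$. Then $x+y\leq x'$ if and only if $y\leq x'-x$. Thus $x'-x$ does not depend on $z$, increases with $x'$, and decreases with $x$. It is also linear in the pair $(x,x')$.

\subsection{Separation}
The first lemma is a variant of the standard sandwich theorem for cones (cf.\ \cite{keimel}).

\begin{lemma}\label{sandwich}
Let $E$ be a cone. Let $p\leq q$ be maps $E\to C$, with $p$ superlinear and $q$ sublinear. Then there is a linear map $u$ with $p\leq u\leq q$. If $E$ is a topological cone, $C=[0,\infty]$, and $q$ is usc, then $u$ can be chosen usc.
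\end{lemma}

\begin{proof}
The hypotheses survive increasing limits of $p$ and decreasing limits of $q$. By Zorn's lemma, we may assume that $p$ cannot be increased, nor $q$ decreased, without violating them. Put
\[
q'(f)=\inf_{g\in E}\big(q(f+g)-p(g)\big).
\]
Since $p(f)+p(g)\leq q(f+g)$, this is well defined and $p\leq q'\leq q$. The properties of differences listed above show that $q'$ is sublinear. In the topological case it is an infimum of usc functions. Therefore $q'=q$, that is,
\[
q(f)+p(g)\leq q(f+g)\quad\text{for all }f,g\in E.
\]
Now fix $f_0\in E$ and put $p'(f)=\sup\{p(g)+tq(f_0): t\geq0,\ g+tf_0=f\}$. This map is superlinear, and $p\leq p'\leq q$ by the last inequality. So $p(f_0)=p'(f_0)\geq q(f_0)$. Hence $p=q$, and this map is linear.
\end{proof}

The finite dimensional separation steps in the next proof are in the spirit of Keimel's proof of the Schr\"oder--Simpson theorem \cite{keimelSS}.

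\begin{theorem}\label{separation}
Let $K,L\subseteq C$ be disjoint closed convex sets, with $K+C\subseteq K$ and $L\neq\varnothing$. Then there is a usc linear function $u$ such that $u<1$ on $L$ and $u>1$ on a neighborhood of $K$.
\end{theorem}

\begin{proof}
We may assume that $K\neq\varnothing$. First fix $x\in K$ and $y\in L$. Since $x\nleq y$, there are open convex sets $W\ni x$ and $V\ni y$ such that no element of $W$ is below an element of $V$. Define
\begin{align*}
p(z)&=\sup\{t>0:z\geq tw\text{ for some }w\in W\},\\
q(z)&=\inf\{t>0:z\leq tv\text{ for some }v\in V\},
\end{align*}
with $\sup\varnothing=0$ and $\inf\varnothing=\infty$. Then $p\leq q$, $p$ is superlinear, $q$ is sublinear, and $q(y)<1$. The set $\{q<c\}$ is the union of the open sets $\{z:z+z'\in tV\}$ over $z'\in C$ and $t<c$, so $q$ is usc. Lemma \ref{sandwich} gives a usc linear function that is $<1$ at $y$ and $\geq1$ on $W$.

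Keep $y$ fixed. By compactness there are usc linear functions $u_1,\dots,u_n$ with $u_i(y)<1$ for all $i$ and $\max_iu_i\geq1$ on a neighborhood of $K$. Let $\Gamma\subseteq C\times[0,\infty]^n$ be the closure of the graph of $(u_i)_i$. The set
\[
E=\{r\in\R_+^n:(z,r)\in\Gamma\text{ for some }z\in K\}
\]
is convex and misses $(-\infty,1)^n$. Hence there is a probability vector $t$ with $\ip tr\geq1$ on $E$. Put $u_y=\sum_i(t_i+\delta)u_i$, with $\delta>0$ so small that $u_y(y)<1$. If a net in $\{u_y\leq1\}$ converged to a point of $K$, a subnet would produce $r\in E$ with $\sum_i(t_i+\delta)r_i\leq 1$. But this sum is at least $1+\delta$. So $u_y>1$ on a neighborhood of $K$.

Finally, finitely many of the open sets $\{u_y<1\}$ cover $L$, say for $y_1,\dots,y_m$. The usc function $\min_iu_{y_i}$ has a maximum $c<1$ on $L$. The convex set
\[
\{\xi\in\R^m:\xi\leq(u_{y_i}(y))_i\text{ for some }y\in L\}
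\]
thus misses $(c,\infty)^m$. Separating the two, we get a convex combination $u$ of the $u_{y_i}$ with $u\leq c$ on $L$. It is $>1$ on a neighborhood of $K$.
\end{proof}

\subsection{Linear inequalities}
The retraction constructed in the next proof is an instance of Wehrung's injectivity theorem \cite{wehrung}.

\begin{proposition}\label{inequalities}
Let $m^1,\dots,m^N\in\R_+^k$, and let $\overline P$ be the closure in $[0,\infty]^k$ of the cone that they generate. Let $b_1,\dots,b_k$ be linear functions on $C$ such that $b(x):=(b_j(x))_j\in\overline P$ for all $x$. If $z,w\in C^k$ satisfy
\[
\sum_jm^v_jz_j\leq\sum_jm^v_jw_j\quad(v=1,\dots,N),
\]
then $\sum_jb_j(z_j)\leq\sum_jb_j(w_j)$.
\end{proposition}

\begin{proof}
Let $I$ be the set of non-zero linear functions on $C$, and put $\hat x=(f(x))_{f\in I}\in[0,\infty]^I$. Theorem \ref{separation}, applied to $x+C$ and $\{y\}$ when $x\nleq y$, shows that $x\mapsto\hat x$ is an order embedding. It preserves the largest element. Apply Lemma \ref{sandwich} to
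\[
p(\xi)=\sup\{x:\hat x\leq\xi\},\qquad q(\xi)=\inf\{x:\xi\leq\hat x\}.
\]
We obtain a linear map $\pi\colon[0,\infty]^I\to C$ with $\pi(\hat x)=x$ for all $x$.

The solutions $(\zeta,\omega)\in\R_+^k\times\R_+^k$ of the system
\begin{equation}\label{system}
\ip{m^v}{\zeta}\leq\ip{m^v}{\omega}\quad(v=1,\dots,N)
\end{equation}
form a polyhedral cone. Let $(\zeta^s,\omega^s)_s$ be a finite family generating it. Every solution $(\zeta,\omega)$ with entries in $[0,\infty]$ is a combination of these generators with coefficients in $[0,\infty]$. Indeed, write $\zeta=\zeta'+\infty e$ and $\omega=\omega'+\infty e'$, where $\zeta',\omega'$ are finite and $e,e'\in\{0,1\}^k$. For large $n$, both $(\zeta',\omega'+ne')$ and $(e,ne')$ solve \eqref{system}, and $(\zeta,\omega)=(\zeta',\omega'+ne')+\infty(e,ne')$.

For each $f\in I$, apply this to the solution $((f(z_j))_j,(f(w_j))_j)$. We get $\xi_s\in[0,\infty]^I$ with $\hat z_j=\sum_s\zeta^s_j\xi_s$ and $\hat w_j=\sum_s\omega_j^s\xi_s$. Put $x_s=\pi(\xi_s)$. Then $z_j=\sum_s\zeta_j^sx_s$ and $w_j=\sum_s\omega_j^sx_s$. By continuity, $\ip{\zeta^s}{m}\leq\ip{\omega^s}{m}$ for all $m\in\overline P$. Therefore
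\[
\sum_jb_j(z_j)=\sum_s\ip{\zeta^s}{b(x_s)}\leq\sum_s\ip{\omega^s}{b(x_s)}=\sum_jb_j(w_j).\qedhere
\]
\end{proof}

\section{Linear functions and paths}\label{secfunctions}

\subsection{The relation $\prec$}
For linear functions $f,g$ on $C$, write $f\prec g$ if the closures of $\{f\geq1\}$ and $\{g\leq1\}$ are disjoint. Clearly $0\prec g$, and $f'\leq f\prec g\leq g'$ implies $f'\prec g'$.

\begin{lemma}\label{prec}
\begin{enumerate}[\rm (i)]
\item If $f\prec g$, then $(1+\delta)f\prec g$ for some $\delta>0$. Moreover, $\limsup f(x_i)\leq\liminf g(y_j)$ whenever the nets $(x_i)$ and $(y_j)$ have the same limit. In particular $f\leq g$.
\item If $K$ and $L$ are as in Theorem \ref{separation}, then there are $f\prec g$ with $f>1$ on $K$ and $g<1$ on $L$.
\item If $f\prec g$, then $f\prec h\prec g$ for some linear function $h$. One can choose $h$ usc, and one can choose $h$ lsc.
\end{enumerate}
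\end{lemma}

\begin{proof}
(i) Two disjoint compact sets stay disjoint if one of them is multiplied by a scalar close to $1$. If the nets converge to $x$ and $\limsup f(x_i)>c>\liminf g(y_j)$, then $x/c$ lies in both closures.

(ii) Obtain $g$ from Theorem \ref{separation}. Then obtain $f$ from the same theorem applied to $K$ and $\overline{\{g\leq1\}}$.

(iii) Theorem \ref{separation}, applied to $\overline{\{f\geq1\}}$ and $\overline{\{g\leq1\}}$, gives a usc $h$. Iterating, we find $f\prec h_1\prec h_2\prec\cdots\prec h\prec g$. The linear function $\sup_nh_n$ is lsc by (i).
\end{proof}

The next theorem is our substitute for the partitions of unity of Lazar and Lindenstrauss \cite{LL}.

\begin{theorem}\label{decomposition}
Let $m^1,\dots,m^N$ and $b_1,\dots,b_k$ be as in Proposition \ref{inequalities}, and let $b_j^-\prec b_j\prec b_j^+$. Then there are linear functions $f_v\prec f_v'$, for $v=1,\dots,N$, such that
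\[
b_j^-\leq\sum_vm_j^vf_v\quad\text{and}\quad\sum_vm_j^vf'_v\leq b_j^+\qquad(j=1,\dots,k).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{prec} (iii), we may assume that each $b_j^-$ is usc and each $b_j^+$ is lsc. Define $M\colon C^k\to C^N$ by $(Mz)_v=\sum_jm^v_jz_j$. In the extended Choquet cone $C^N$, consider the compact convex sets
\[
K=\Big\{Mz:\sum_jb_j^-(z_j)\geq1\Big\}+C^N,\qquad L=\Big\{Mw:\sum_jb_j^+(w_j)\leq1\Big\}.
\]
There is $\delta>0$ with $(1+\delta)b_j^-\leq b_j\leq b_j^+$ for all $j$. So $K$ and $L$ are disjoint by Proposition \ref{inequalities}. Choose linear functions $F\prec F'$ on $C^N$ with $F>1$ on $K$ and $F'<1$ on $L$. Let $f_v\prec f'_v$ be their restrictions to the $v$-th copy of $C$. Taking $z$ and $w$ supported on the $j$-th coordinate, we see that
\[
b_j^-(x)\geq1\implies\sum_vm_j^vf_v(x)>1,\qquad b_j^+(x)\leq1\implies\sum_vm_j^vf'_v(x)<1.
\]
The theorem follows by homogeneity.
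\end{proof}

\subsection{The cone $\D$}
We give $\D$ the pointwise operations and the topology of convergence at the continuity points of the limit. Equivalently, $\lambda_i\to\lambda$ if
\[
\limsup\lambda_i(t)\leq\lambda(s)\leq\liminf\lambda_i(s)\quad\text{for all }0<s<t.
\]
By Helly's selection theorem, $\D$ is a compact topological cone. Define
\[
d(\lambda,\mu)=\inf\{\varepsilon>0:\lambda(t+\varepsilon)\leq\mu(t)\text{ and }\mu(t+\varepsilon)\leq\lambda(t)\text{ for all }t>0\}.
\]
This is the metric used by Ciuperca and Elliott in \cite{CE}. It does not induce the topology of $\D$. That topology is induced by the L\'evy metric $d_0$, which is defined in the same way from the inequality $\arctan\lambda(t+\varepsilon)\leq\arctan\mu(t)+\varepsilon$ and its symmetric counterpart. Note that $d_0\leq d$.

For $r\in(0,1]$, define the \emph{dilation} $R_r\colon\D\to\D$ by $(R_r\lambda)(t)=\lambda(t/r)$. It is continuous and linear. On $\D^n$ we let $R_r$ act coordinatewise, and we extend $d$ and $d_0$ by taking the maximum over the coordinates. The following properties are immediate from the definitions:
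\begin{enumerate}[(D1)]
\item $\{(\lambda,\mu):d(\lambda,\mu)\leq\varepsilon\}$ is a closed subcone of $\D^n\times\D^n$, invariant under each $R_r\times R_r$.
\item $d(R_r\lambda,R_{r'}\lambda)\leq|r-r'|$.
\end{enumerate}

\begin{definition}
A path on $C$ is a family $a=(a_t)_{t>0}$ of linear functions such that $a_t=0$ for $t\geq1$, $a_t\prec a_s$ for $s<t$, and $a_s=\sup_{t>s}a_t$ for all $s$.
\end{definition}

By Lemma \ref{prec} (i), a path defines a continuous linear map $a\colon C\to\D$, given by $a(x)(t)=a_t(x)$.

\begin{lemma}\label{paths}
If $f\prec g$ and $0<\rho<1$, then there is a path $a$ with $f\leq a_\rho$ and $a_t\leq g$ for all $t$. The paths separate the points of $C$. If $C$ is metrizable, countably many of them do.
\end{lemma}

\begin{proof}
Fix a rational $q_0\in(\rho,1)$, and put $u_0=g$, $u_{q_0}=f$, $u_1=0$. By repeated interpolation, define $u_q$ for all $q\in\Q\cap[0,1]$ so that $u_{q'}\prec u_q$ when $q<q'$. Then $a_t=\sup_{q>t}u_q$ is the required path. If $x\nleq y$, Lemma \ref{prec} (ii) gives $f\prec g$ with $g(y)<1<f(x)$, and the resulting path separates $x$ from $y$. In the metrizable case, the complement of the diagonal in $C\times C$ is Lindel\"of.
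\end{proof}

Let $\Lsc(C)$ be the set of lsc linear functions on $C$. As in \cite{ERS}, let $\LL(C)$ consist of the suprema of the increasing sequences $(h_n)_n$ in $\Lsc(C)$ such that $h_n$ is continuous wherever $h_{n+1}$ is finite. Robert \cite{robert} asked whether $\LL(T(A))=\Lsc(T(A))$ for every separable $A$; see also \cite{cantier}. We record the answer, although we shall not need it later.

\begin{theorem}\label{reflexive}
If $C$ is metrizable, then $\LL(C)=\Lsc(C)$.
\end{theorem}

\begin{proof}
Let $f\in\Lsc(C)$ and $L=\{f\leq1\}$. If $f(x)>1$, Theorem \ref{separation} with $K=x+C$ gives $u\prec f$ with $u(x)>1$. If $u_1,u_2\prec f$ are usc, the same theorem with $K=\{x_1+x_2:u_1(x_1)+u_2(x_2)\geq1\}$ gives $u\prec f$ with $u_1,u_2\leq u$. Using interpolation and the Lindel\"of property of $\{f>1\}$, we obtain $f_1\prec f_2\prec\cdots$ in $\Lsc(C)$ with supremum $f$.

Choose a usc $g_n$ with $f_n\prec g_n\prec f_{n+1}$, and a path $a$ with $f_n\leq a_t\leq g_n$ for $t\leq1/2$. Put $h_n=2\int_0^{1/2}a_t\,dt$. Then $f_n\leq h_n\leq f_{n+1}$, and $h_n$ is lsc by Fatou's lemma. If $h_{n+1}(x)<\infty$, then $g_n$ is bounded near $x$, so $h_n$ is continuous at $x$ by dominated convergence.
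\end{proof}

\section{Projective limits of powers of $\D$}\label{seclimits}

Call a set or multiset $Y$ in $(0,1]$ \emph{$\eta$-fine} if, for each $y\in Y$, every point of $(0,y]$ is at distance at most $\eta$ from some point of $Y$. The empty set is $\eta$-fine.

\begin{definition}\label{deffine}
A map $H\colon\D^N\to\D^n$ is $\eta$-fine if there are finite $\eta$-fine multisets $h_{iv}$ such that
\[
(H\lambda)_i=\sum_{v=1}^N\sum_{c\in h_{iv}}R_c\lambda_v\quad(i=1,\dots,n).
\]
A projective sequence $H_n\colon\D^{N_{n+1}}\to\D^{N_n}$ is fine if $H_n$ is $\eta_n$-fine with $\eta_n\to0$.
\end{definition}

Such maps $H$ are continuous and linear, and they commute with dilations. By (D1), they do not increase $d$.

\subsection{The factorization step}
We need a finite dimensional separation lemma, related to the separation theorem of \cite{APRT}.

\begin{lemma}\label{finitesep}
Let $Z\subseteq[0,\infty]^k$ be a closed subcone, and let $y'\leq y$ in $[0,\infty]^k$. Suppose that no $z\in Z$ satisfies $y'\leq z\leq y$. Then there are $\alpha,\beta\in\Q_+^k$ such that $\ip\alpha z\leq\ip\beta z$ for all $z\in Z$, but $\ip{\alpha}{y'}>\ip\beta y$.
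\end{lemma}

\begin{proof}
Let $F=\{j:y_j<\infty\}$. Let $E$ be the convex cone of those $\xi\in\R^k$ for which some $z\in Z$ satisfies $\xi\leq z$, with equality on $F$. Let $Q_n$ be the compact convex set of those $\xi\in\R^k$ with $y'_j\leq\xi_j\leq y_j$ for $j\in F$ and $\xi_j=\min(n,y'_j)$ for $j\notin F$. If the closure of $E$ met every $Q_n$, compactness of $Z$ would give $z\in Z$ with $y'\leq z\leq y$. Hence there are $n$ and $\gamma\in\R^k$ such that $\ip\gamma\cdot\leq0$ on $E$ and $\ip\gamma\cdot>0$ on $Q_n$.

The first inequality shows that the negative part $\gamma^-$ is supported in $F$, and that $\ip{\gamma^+}z\leq\ip{\gamma^-}z$ for all $z\in Z$ that are finite on $F$. The second gives $\ip{\gamma^+}{y'}>\ip{\gamma^-}y$. Choose rational $\alpha\leq\gamma^+$ and $\beta\geq\gamma^-$, with the support of $\beta$ equal to $F$, close enough to preserve this strict inequality. If $z\in Z$ is not finite on $F$, then $\ip\beta z=\infty$. So $\alpha$ and $\beta$ are as required.
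\end{proof}

For a tuple $a=(a^1,\dots,a^n)$ of paths, let $C_a$ be the closed subcone of $\D^n$ generated by the elements $R_ra(x)$, with $r\in(0,1]$ and $x\in C$.

\begin{theorem}\label{factorization}
Let $a=(a^1,\dots,a^n)$ be paths on $C$, and let $\eta>0$. Then there are paths $g=(g^1,\dots,g^N)$ and an $\eta$-fine map $H\colon\D^N\to\D^n$ such that
\begin{enumerate}[\rm (i)]
\item $d_0(H\lambda,C_a)\leq\eta$ for all $\lambda\in\D^N$,
\item $d(a(x),Hg(x))\leq\eta$ for all $x\in C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\varepsilon=\eta/4$. Choose $\rho\in(0,1)$ and an integer $\Lambda\geq2$ with $1-\rho^2\leq\varepsilon$ and $\rho^{\Lambda-1}\leq\varepsilon$. When estimating $d$ we only need to consider points $s=t+\varepsilon<1$ with $t>0$. These satisfy
\begin{equation}\label{grid}
\rho^2s\geq t\quad\text{and}\quad s\in[\rho^l,\rho^{l-1})\text{ for some }1\leq l\leq\Lambda-1.
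\end{equation}

\emph{Step 1: discretization.} Let $k=n\Lambda$, and index the coordinates of $[0,\infty]^k$ by the pairs $(i,l)$ with $1\leq i\leq n$ and $1\leq l\leq\Lambda$. Put $b_{i,l}=a^i_{\rho^l}$. Define the shift $\sigma$ by $(\sigma m)_{i,l}=m_{i,l-1}$, where $m_{i,0}=0$. Let $Z$ be the closed subcone of $[0,\infty]^k$ generated by the vectors $\sigma^pb(x)$, with $p\geq0$ and $x\in C$. Then $\sigma Z\subseteq Z$. By Lemma \ref{prec} (i), there is a rational $\delta>0$ such that $Z$ is contained in
\[
W_0=\{m\in[0,\infty]^k:(1+\delta)\sigma m\leq m\}.
\]
Define a continuous linear map $\iota\colon W_0\to\D^n$ by
\[
\iota(m)_i(t)=m_{i,\min(l,\Lambda)}\quad\text{for }t\in[\rho^l,\rho^{l-1}),\ l\geq1.
\]
The vector $\sigma^pb(x)$ lists the values of $R_{\rho^p}a(x)$ at the points $\rho^l$. So $d(\iota(\sigma^pb(x)),R_{\rho^p}a(x))\leq\varepsilon$ by \eqref{grid}. By (D1) and compactness, every element of $\iota(Z)$ is within $d$-distance $\varepsilon$ of an element of $C_a$.

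\emph{Step 2: choice of a polyhedral cone.} Call $(\alpha,\beta)\in\Q_+^k\times\Q_+^k$ \emph{valid} if $\ip\alpha z\leq\ip\beta z$ on $Z$. For a finite set $\cF$ of valid pairs, put
\[
W_\cF=\{m\in W_0:\ip{\alpha}{\sigma m}\leq\ip\beta m\text{ for all }(\alpha,\beta)\in\cF\}.
\]
These compact sets decrease as $\cF$ grows. Let $m$ belong to their intersection. By Lemma \ref{finitesep}, there is $z\in Z$ with $\sigma m\leq z\leq m$. Then $d(\iota(m),\iota(z))\leq\varepsilon$ by \eqref{grid}, so $\iota(m)$ is within $d$-distance $2\varepsilon$ of an element of $C_a$. By (D1), the same holds for sums of dilations of such elements $\iota(m)$. By compactness, we can therefore fix $\cF$ such that
\begin{equation}\label{near}
d_0\Big(\sum_{p=0}^\Lambda R_{\rho^p}\iota(m_{(p)}),\,C_a\Big)<3\varepsilon\quad\text{for all }m_{(0)},\dots,m_{(\Lambda)}\in W_\cF.
\end{equation}
The set $P=W_\cF\cap\R_+^k$ is a rational polyhedral cone. Let $m^1,\dots,m^N$ be integer vectors that generate it.

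\emph{Step 3: $Z$ lies in the closure of $P$.} Let $z\in Z$. Let $e\in\{0,1\}^k$ indicate its infinite coordinates, and let $z'$ be $z$ with these coordinates replaced by $0$. For $T>0$ put
\[
z(T)=z'+\sum_{p=0}^{\Lambda-1}T^{p+1}\sigma^pe.
\]
Since $\sigma e\leq e$, the vector $z(T)$ agrees with $z$ at the finite coordinates of $z$, and it increases to $z$ as $T\to\infty$. We check that $z(T)\in P$ for large $T$.

Let $(\alpha,\beta)\in\cF$. If $\ip\beta e=0$, then
\[
\ip\alpha{\sigma z(T)}\leq\ip\alpha z\leq\ip\beta z=\ip\beta{z(T)}.
\]
Suppose that $\ip\beta e>0$. We have $\infty e=\lim_jz/j\in Z$, and so $\infty\sigma^pe\in Z$ for all $p$. Thus $\ip\alpha{\sigma^pe}>0$ implies $\ip\beta{\sigma^pe}>0$. For $p\geq1$, the first of these numbers is the coefficient of $T^p$ in $\ip\alpha{\sigma z(T)}$, and the second is the coefficient of $T^{p+1}$ in $\ip\beta{z(T)}$. The latter polynomial is not constant, so it has the larger degree. It therefore dominates for large $T$.

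The inequality $(1+\delta)\sigma z(T)\leq z(T)$ holds at the finite coordinates of $z$ because $z\in W_0$. At the other coordinates it holds for large $T$, by the same comparison of degrees.

\emph{Step 4: the map $H$.} Let $h_{iv}$ contain $\rho^{l-1}$ with multiplicity $m^v_{i,l}-m^v_{i,l-1}$, for $l=1,\dots,\Lambda$. Since $m^v\in W_0$, once one of these multiplicities is positive, so are all later ones. Hence $h_{iv}$ is $\varepsilon$-fine. Let $H$ be the associated map. By construction,
\begin{equation}\label{count}
\#\{c\in h_{iv}:c>t\}=\iota(m^v)_i(t).
\end{equation}

It suffices to prove (i) when each coordinate of $\lambda$ is a finite positive combination of functions $1_{(0,r)}$, since such $\lambda$ are dense. In this case \eqref{count} shows that $H\lambda$ is a finite sum of terms $R_r\iota(m)$ with $m\in P$. Replace each $r$ by a number $\rho^p$ with $0\leq p\leq\Lambda$ and $|r-\rho^p|\leq\varepsilon$. By (D1) and (D2), this moves the sum by at most $\varepsilon$. The new sum has the form considered in \eqref{near}, and (i) follows.

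\emph{Step 5: the paths $g^v$.} By Step 3, Theorem \ref{decomposition} applies to $a^i_{\rho^{l-1}}\prec b_{i,l}\prec a^i_{\rho^{l+1}}$. It gives $f_v\prec f'_v$ such that
\[
a^i_{\rho^{l-1}}\leq\sum_vm^v_{i,l}f_v,\qquad\sum_vm^v_{i,l}f'_v\leq a^i_{\rho^{l+1}}
\]
for all $(i,l)$. By Lemma \ref{paths}, choose paths $g^v$ with $f_v\leq g^v_\rho$ and $g^v_t\leq f'_v$ for all $t$. Fix $i$ and put $S_t=\sum_v\sum_{c\in h_{iv}}g^v_{t/c}$, so that $S_t(x)=(Hg(x))_i(t)$. Let $t,s,l$ be as in \eqref{grid}. Using \eqref{count} at $s$ and at $\rho s$, we get
\begin{gather*}
S_s\leq\sum_vm^v_{i,l}f'_v\leq a^i_{\rho^{l+1}}\leq a^i_{\rho^2s}\leq a^i_t,\\
a^i_s\leq a^i_{\rho^l}\leq\sum_vm^v_{i,l+1}f_v\leq S_{\rho^2s}\leq S_t.
\end{gather*}
This proves (ii).
\end{proof}

\subsection{The limit and its automorphism}

\begin{theorem}\label{limit}
Let $C$ be a metrizable extended Choquet cone. Then $C$ is isomorphic to the cone of fixed points of an automorphism of the limit of a fine projective sequence.
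\end{theorem}

\begin{proof}
For a path $a$, define paths $a^\sharp$ and $a^\flat$ by $a^\sharp_t=a_{t^2}$ and $a^\flat_t=a_{\sqrt t}$. Fix a sequence of paths that separates the points of $C$. We construct tuples of paths $a^{(n)}$, of length $N_n$, and maps $H_n\colon\D^{N_{n+1}}\to\D^{N_n}$. Write $H_{j,n}=H_j\cdots H_{n-1}$ for $j\leq n$.

Start with any $a^{(1)}$. Given $a^{(n)}$, choose $0<\eta_n\leq2^{-n}$ such that
\begin{equation}\label{modulus}
d_0(\lambda,\lambda')\leq\eta_n\implies d_0(H_{j,n}\lambda,H_{j,n}\lambda')\leq2^{-n}\quad\text{for all }j\leq n.
\end{equation}
Apply Theorem \ref{factorization} to $a^{(n)}$ and $\eta_n$, obtaining $g$ and $H$. Let $a^{(n+1)}$ list the entries of $g$, the $n$-th separating path, and $a,a^\sharp,a^\flat$ for every entry $a$ of $a^{(n)}$. Let $H_n$ be $H$, extended by empty multisets at the added coordinates. The sequence $(H_n)_n$ is fine.

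Let $\cA$ be the countable set of all paths that appear. For $r\in(0,1]$ and $x\in C$ put
\[
[r,x]=(R_ra(x))_{a\in\cA}\in\D^\cA,
\]
and let $\widetilde C$ be the closure of the set of finite sums of these elements. It is a compact metrizable cone. The coordinate projection $\pi_n\colon\widetilde C\to\D^{N_n}$ has range $C_{a^{(n)}}$.

We first show that $\widetilde C\cong\varprojlim(\D^{N_n},H_n)$. The inequality $d(\pi_n\mu,H_n\pi_{n+1}\mu)\leq\eta_n$ holds for $\mu=[1,x]$, and hence for all $\mu\in\widetilde C$ by (D1). So $\psi_j=\lim_nH_{j,n}\pi_n$ exists uniformly in $d_0$. It is continuous and linear, and
\[
H_j\psi_{j+1}=\psi_j,\qquad d(\psi_j\mu,H_{j,n}\pi_n\mu)\leq2^{1-n}\quad(j\leq n).
\]
Thus $\psi=(\psi_j)_j$ maps $\widetilde C$ into the projective limit. If $\psi\mu=\psi\mu'$, then $d(\pi_n\mu,\pi_n\mu')\to0$. Every $a\in\cA$ is an entry of $a^{(n)}$ for all large $n$, so $\mu=\mu'$. Now let $(\lambda_n)_n$ belong to the projective limit. By Theorem \ref{factorization} (i), there are $\mu^n\in\widetilde C$ with $d_0(\lambda_n,\pi_n\mu^n)\leq\eta_n$. By \eqref{modulus}, $d_0(\lambda_j,\psi_j\mu^n)\leq3\cdot2^{-n}$ for $j\leq n$. Hence $\psi$ has dense range. By compactness, it is an isomorphism.

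Next, define $\Theta\colon\D^\cA\to\D^\cA$ by
\[
(\Theta\mu)_a(t)=\mu_{a^\sharp}(\sqrt t).
\]
This is an automorphism, because $a\mapsto a^\sharp$ is a bijection of $\cA$. We have $\Theta[r,x]=[r^2,x]$, so $\Theta$ restricts to an automorphism of $\widetilde C$. The map $x\mapsto[1,x]$ is a continuous linear injection of $C$ into the fixed points of $\Theta$ in $\widetilde C$. It remains to show that it is onto them.

Let $\mu\in\widetilde C$ be fixed by $\Theta$. Write $\mu=\lim_n\mu^n$, where $\mu^n=\sum_l[r_{nl},x_{nl}]$ is a finite sum. Let $y_n$ be the sum of those $x_{nl}$ for which $r_{nl}\geq1/2$. Passing to a subsequence, assume that $y_n\to y$. Let $p\in\Z$ and $c=2^{-2^p}$. Then $\Theta^p\mu^n=\sum_l[r_{nl}^{2^p},x_{nl}]$, and $r_{nl}^{2^p}\geq c$ exactly when $r_{nl}\geq1/2$. Hence, for $a\in\cA$,
\[
R_ca(y_n)\leq(\Theta^p\mu^n)_a\text{ on }(0,\infty),\qquad(\Theta^p\mu^n)_a\leq a(y_n)\text{ on }(c,\infty),
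\]
pointwise. Since $\Theta^p\mu^n\to\mu$, we get $R_ca(y)\leq\mu_a$ on $(0,\infty)$ and $\mu_a\leq a(y)$ on $(c,\infty)$. Let $p\to-\infty$ in the first inequality and $p\to\infty$ in the second. This gives $\mu_a=a(y)$, that is, $\mu=[1,y]$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

We recall some facts from \cite{ERS}. A net in $T(A)$ converges to $\tau$ if
\[
\limsup\tau_i((a-\varepsilon)_+)\leq\tau(a)\leq\liminf\tau_i(a)\quad\text{for all }a\in A_+,\ \varepsilon>0.
\]
The idempotents of $T(A)$ are the traces $\tau_I$ that equal $0$ on a closed two-sided ideal $I$ and $\infty$ elsewhere. We have $\s(\tau)=\tau_I$, where $I$ is the closed span of the positive elements on which $\tau$ is finite. The functor $T$ turns inductive limits into projective limits (\cite[Theorem 3.12]{ERS}). In particular, if $U$ is a UHF algebra, then restriction to $A\otimes1$ and to $A\otimes e_{11}$ gives $T(A\otimes U)\cong T(A)$ and $T(A\otimes\cK)\cong T(A)$. We write $d_\tau(a)=\sup_n\tau(a^{1/n})$ for a positive contraction $a$. Throughout this section, $U=\bigotimes_{k\geq1}M_{2^k}$.

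\subsection{Realizing the projective limit}
We use two results on the Cuntz semigroup.
\begin{enumerate}[(C1)]
\item Let $B$ be exact and absorb the Jiang--Su algebra, and suppose that $0$ is the only compact element of $\Cu(B/I)$ for every ideal $I$. Then $[a]\mapsto(\tau\mapsto d_\tau(a))$ is an isomorphism of ordered monoids from $\Cu(B)$ onto $\LL(T(B))$. This is \cite[Theorems 4.4 and 6.6]{ERS}, since all elements of $\Cu(B)$ are purely non-compact, and lsc 2-quasitraces on $B$ are traces (\cite[Remark 2.29 (i)]{BK}).
\item Let $B$ be the inductive limit of a sequence of C*-algebras $C_0((0,1],F_n)$, with $F_n$ finite dimensional. Then every automorphism of $\Cu(B)$ that fixes the class of a strictly positive element is induced by an automorphism of $B$. This is a case of \cite[Corollary 1]{CES}.
\end{enumerate}

\begin{theorem}\label{realization}
Let $E$ be the limit of a fine projective sequence. Then there is a sequential inductive limit $B$ of C*-algebras $C_0((0,1],F_n)$, with $F_n$ finite dimensional, such that $T(B)\cong E$ and every automorphism of the topological cone $T(B)$ is induced by an automorphism of $B$.
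\end{theorem}

\begin{proof}
Let $H_n\colon\D^{N_{n+1}}\to\D^{N_n}$ be given by the $\eta_n$-fine multisets $h^n_{iv}$. Put $B_n=\bigoplus_{i=1}^{N_n}C_0((0,1],M_{k_n})$. Define $\phi_n\colon B_n\to B_{n+1}$ by
\[
\phi_n(f)_v(r)=\mathrm{diag}\big(f_i(cr):1\leq i\leq N_n,\ c\in h^n_{iv}\big)\oplus0,
\]
where the sizes $k_n$ are chosen recursively, large enough for this to make sense. Let $B_\infty$ be the inductive limit.

Let $I$ be an ideal of $B_\infty$, and let $I_n$ be its preimage in $B_n$. Then $I_n$ consists of the $f$ such that each $f_i$ vanishes on a certain closed set $Y_{n,i}\subseteq(0,1]$. Since $I_n=\phi_n^{-1}(I_{n+1})$,
\[
Y_{n,i}=\bigcup_v\bigcup_{c\in h^n_{iv}}cY_{n+1,v}.
\]
Being $\eta$-fine is preserved by unions and by multiplication by numbers in $(0,1]$. Hence $Y_{n,i}$ is $\eta_n$-fine, and by iteration it is $\eta_m$-fine for all $m\geq n$. As it is closed,
\begin{equation}\label{intervals}
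Y_{n,i}=(0,r_{n,i}]\quad\text{for some }r_{n,i}\in[0,1].
\end{equation}

Let $e_i\in B_n$ be the function $r\mapsto re_{11}$ in the $i$-th summand. Define
\[
\Delta_n\colon T(B_n)\to\D^{N_n},\qquad\Delta_n(\tau)_i(t)=d_\tau((e_i-t)_+).
\]
This map is linear and continuous, and $\Delta_n(\tau\circ\phi_n)=H_n\Delta_{n+1}(\tau)$. It is also onto. Indeed, given $\lambda\in\D$, let $r=\inf\{t:\lambda(t)<\infty\}$, and let $\nu$ be the Radon measure on $(r,1]$ with $\nu((t,1])=\lambda(t)$ for $t>r$. The trace that equals $\nu\otimes\mathrm{Tr}$ on $C_0((r,1],M_{k_n})$ and $\infty$ elsewhere in the summand gives $\lambda$. By compactness, the induced map $\Delta\colon T(B_\infty)\to E$ is onto.

To prove that $\Delta$ is injective, let $\tau\in T(B_\infty)$ and write $\s(\tau)=\tau_I$. The pullback $\tau_n\in T(B_n)$ satisfies $\s(\tau_n)=\tau_{I_n}$, because pulling back is continuous and linear. So $\tau_n$ is densely finite on $I_n$ and infinite outside it. By \eqref{intervals}, on the $i$-th summand of $I_n$ it is given by a Radon measure $\nu$ on $(r_{n,i},1]$. Then $\Delta_n(\tau_n)_i(t)$ equals $\nu((t,1])<\infty$ for $t>r_{n,i}$, and equals $\infty$ for $t<r_{n,i}$. Thus $\Delta_n(\tau_n)$ determines $r_{n,i}$ and $\nu$, and hence $\tau_n$. This shows that $\Delta$ is an isomorphism.

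Put $B=B_\infty\otimes U\otimes\cK$. It is an inductive limit of the stated form, and $T(B)\cong E$. It is nuclear, absorbs the Jiang--Su algebra, and has stable rank one. Its quotients have the form $(B_\infty/I)\otimes U\otimes\cK$. By \eqref{intervals}, they are inductive limits of C*-algebras without non-zero projections, so they have none themselves. In the stable rank one case, compact elements of the Cuntz semigroup are classes of projections (\cite[Theorem 3.5]{BC}). So (C1) applies, and $\Cu(B)\cong\LL(T(B))$.

Let $\theta$ be an automorphism of $T(B)$. Then $f\mapsto f\circ\theta$ is an automorphism of $\LL(T(B))$, and hence of $\Cu(B)$. It fixes the largest element, which is the class of a strictly positive element because $B$ is stable. By (C2), there is an automorphism $\alpha$ of $B$ with $d_{\tau\circ\alpha}=d_{\theta(\tau)}$ for all $\tau$. Since $d_\tau$ determines $\tau$, we get $\tau\circ\alpha=\theta(\tau)$.
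\end{proof}

\subsection{Passing to fixed points}
Let $\gamma$ be the automorphism of $U$ that acts on each factor $M_{2^k}$ by conjugation with the cyclic shift. The next lemma adapts a familiar argument for Rokhlin automorphisms to extended-valued traces.

\begin{lemma}\label{crossed}
Let $\alpha$ be an automorphism of a C*-algebra $B$, and let $A=(B\otimes U)\rtimes_{\alpha\otimes\gamma}\Z$. Then $T(A)\cong\{\tau\in T(B):\tau\circ\alpha=\tau\}$.
\end{lemma}

\begin{proof}
Put $\beta=\alpha\otimes\gamma$. The isomorphism $T(B\otimes U)\cong T(B)$ matches the $\beta$-invariant traces with the $\alpha$-invariant ones. Restriction is a continuous linear map from $T(A)$ to the $\beta$-invariant traces. By compactness, it suffices to show that this map is bijective. Let $\Phi\colon A\to B\otimes U$ be the canonical expectation, and let $u$ be the canonical unitary multiplier.

For $x\in A$ put $x_n=\Phi(xu^{-n})$. Then $\Phi(xx^*)=\sum_nx_nx_n^*$ and $\Phi(x^*x)=\sum_n\beta^{-n}(x_n^*x_n)$, with convergence in norm. An lsc trace is additive on norm convergent series of positive elements. So if $\tau\in T(B\otimes U)$ is invariant, then $\tau\circ\Phi$ is an lsc trace extending it. This proves surjectivity.

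For injectivity, we show that $\tau=\tau\circ\Phi$ for every $\tau\in T(A)$. Let $\hat\beta$ be the dual action. Let $\omega$ be a root of unity whose order is a power of $2$. For all large $k$, the factor $M_{2^k}$ contains a diagonal unitary $v_k$ with $\gamma(v_k)=\bar\omega v_k$. Then $\mathrm{Ad}(1\otimes v_k)\to\hat\beta_\omega$ pointwise on $A$. By lower semicontinuity, $\tau\circ\hat\beta_\omega\leq\tau$, first for these $\omega$ and then for all $\omega$ in the circle. Replacing $\omega$ by $\bar\omega$ gives equality.

For $a\in A_+$ put $a_n=n\int_0^{1/n}\hat\beta_{\exp(2\pi is)}(a)\,ds$. This is a limit of convex combinations of elements $\hat\beta_\omega(a)$, so $\tau(a_n)\leq\tau(a)$. Since $a_n\to a$, it follows that $\tau(a_n)\to\tau(a)$. On the other hand, $\Phi(a)=\frac1n\sum_{\omega^n=1}\hat\beta_\omega(a_n)$, so $\tau(\Phi(a))=\tau(a_n)$ for every $n$. Hence $\tau(\Phi(a))=\tau(a)$.
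\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(iv): This is \cite[Theorems 3.3 and 3.7]{ERS}; see also \cite[Section 3]{MR}.

(iv)$\Rightarrow$(iii): This is Theorem \ref{limit}.

(iii)$\Rightarrow$(ii): Theorem \ref{realization} gives $B$ and an automorphism $\alpha$ of $B$ whose cone of invariant traces is isomorphic to $C$. By Lemma \ref{crossed}, $C\cong T((B\otimes U)\rtimes\Z)$. The C*-algebra $B\otimes U$ is again an inductive limit of the required form, and the crossed product is separable and nuclear.

(ii)$\Rightarrow$(i): This is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dini}]
Let $X$ be a Dini space. Let $C$ be the set of closed subsets of $X$, with union as addition and with scalars acting trivially. Its algebraic order is inclusion, which makes it a distributive lattice. Give $C$ the Fell topology, generated by the sets
\[
\{F:F\cap V\neq\varnothing\}\quad\text{and}\quad\{F:F\cap K=\varnothing\},
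\]
where $V$ is open and $K$ is compact. Since $X$ is locally compact and second countable, this topology is compact and metrizable (\cite{fell}). The form of the generating sets shows that union is continuous. These sets are closed under unions, so they are convex. Thus $C$ is a metrizable extended Choquet cone.

By Theorem \ref{main}, $C\cong T(A)$ for a separable nuclear $A$. All elements of $C$ are idempotent, so the ideal lattice of $A$ is anti-isomorphic to $C$. Hence $\mathrm{Prim}(A)$ and $X$ have isomorphic lattices of open sets. Both spaces are sober, so they are homeomorphic.
\end{proof}

\section{A non-metrizable cone}\label{secnonmetr}

We use Kuratowski's free set theorem \cite{kuratowski}: if $|\Omega|\geq\aleph_2$ and a finite set $J_{ij}\subseteq\Omega$ is assigned to each two-element set $\{i,j\}\subseteq\Omega$, then there are distinct $i,j,k$ with $k\notin J_{ij}$, $i\notin J_{jk}$, and $j\notin J_{ik}$. The use of this theorem against a triangle inequality is due to Wehrung \cite{wehrung98} and to R\r{u}\v{z}i\v{c}ka, T\r{u}ma, and Wehrung \cite{RTW}, who treated algebraic representation problems.

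\subsection{Constructing the cone}
Let $|\Omega|=\aleph_2$. By recursion on the finite sets $J\subseteq\Omega$, we define finite sets $X_J$, cones $C_J=[0,\infty]^{X_J}$, and maps $C_J\to C_I$, for $I\subseteq J$, given by stochastic matrices. Denote the basis vectors of $C_J$ by $\delta_\xi$. Call a vector \emph{special} if it equals $(\delta_\xi+\delta_{\xi'})/2$, where $\xi=\xi'$ is allowed.

Let $X_\varnothing=\{*\}$ and $X_{\{i\}}=\{0,1\}$, with $\delta_0$ and $\delta_1$ both mapping to $\delta_*$. For $|J|\geq2$, let $X_J$ be the set of all families $\xi=(\xi_I)_{I\subsetneq J}$ of special vectors $\xi_I\in C_I$ that are compatible with the maps already defined. Let $C_J\to C_I$ send $\delta_\xi$ to $\xi_I$. Put $C=\varprojlim C_J$. By \cite[Section 2]{MR}, this is an extended Choquet cone satisfying (a) and (b).

Suppose that compatible special vectors $x_J$ are given for all $J$ in a collection that is closed under subsets and contains the singletons. Then they extend to an element of $C$: at each missing $J$, recursively, put $x_J=\delta_\xi$ with $\xi=(x_I)_{I\subsetneq J}$.

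For $S\subseteq\Omega$, let $y^S\in C$ be obtained in this way from $y^S_\varnothing=\delta_*$ and $y^S_{\{i\}}=\delta_{1_S(i)}$. Each $y^S_J$ is a basis vector that depends only on $S\cap J$. Thus $S\mapsto y^S$ embeds $\{0,1\}^\Omega$ in $C$, and $C$ has weight $\aleph_2$.

\subsection{The obstruction}
\begin{proof}[Proof of Theorem \ref{counter}]
Suppose that $C\cong T(A)$, and identify the two cones. For an idempotent $w$, let $I_w$ be the corresponding ideal, and let $\|a\|_w$ be the norm of the image of $a$ in $A/I_w$. Then $\|a\|_{w+w'}=\max(\|a\|_w,\|a\|_{w'})$. We have $\|a\|_w\leq t$ if and only if $w((|a|-t)_+)=0$. By the definition of the topology of $T(A)$, the function $w\mapsto\|a\|_w$ is therefore continuous on the compact set of idempotents.

Write $\infty x=\sup_nnx$ and $w^S=\infty y^S$. The elements $w^S$ form a compact set of non-zero idempotents. So there is $e\in A_+$ with $\|e\|_{w^S}\geq1$ for all $S$.

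Fix $i\in\Omega$. The idempotents $v_0=\sup_{S\not\ni i}w^S$ and $v_1=\sup_{S\ni i}w^S$ are limits of finite sums of the elements $w^S$ involved. Their $\{i\}$-coordinates are thus $\infty\delta_0$ and $\infty\delta_1$. An element below both has $\varnothing$-coordinate $0$, and so it is $0$, since the connecting matrices are stochastic. It follows that $I_{v_0}+I_{v_1}=A$. Choose $z_i\in I_{v_0}$ with $e-z_i\in I_{v_1}$. Then $z_i\equiv1_S(i)e$ modulo $I_{w^S}$ for every $S$. Hence
\begin{equation}\label{norms}
\|z_i-z_j\|_{w^S}=0\ \text{ if }1_S(i)=1_S(j),\qquad\|z_i-z_j\|_{w^S}\geq1\ \text{ otherwise}.
\end{equation}

By continuity and compactness, for each pair $\{i,j\}$ there is a finite set $J_{ij}$ such that $\|z_i-z_j\|_w$ and $\|z_i-z_j\|_{w'}$ differ by less than $1/4$ whenever the idempotents $w$ and $w'$ have the same $J_{ij}$-coordinate. Kuratowski's theorem gives three elements, which we call $1,2,3$, with $3\notin J_{12}$, $1\notin J_{23}$, and $2\notin J_{13}$. For finite $J$ not containing $\{1,2,3\}$, put
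\[
x_J=\begin{cases}
\frac12\big(y^\varnothing_J+y^{\{1,2\}}_J\big)&\text{if }3\notin J,\\[2pt]
\frac12\big(y^\varnothing_J+y^{\{2,3\}}_J\big)&\text{if }1\notin J,\\[2pt]
\frac12\big(y^{\{1\}}_J+y^{\{3\}}_J\big)&\text{if }2\notin J.
\end{cases}
\]
This is consistent: if $J$ omits two of the three elements and $k$ is the remaining one, then both applicable formulas give $\frac12(y_J^\varnothing+y_J^{\{k\}})$. These compatible special vectors extend to some $x\in C$. Let $w=\infty x$. By \eqref{norms} and the choice of the sets $J_{ij}$,
\[
\|z_1-z_2\|_w<\tfrac14,\qquad\|z_2-z_3\|_w<\tfrac14,\qquad\|z_1-z_3\|_w>\tfrac34.
\]
This contradicts the triangle inequality in $A/I_w$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APRT} R. Antoine, F. Perera, L. Robert, and H. Thiel, \emph{Traces on ultrapowers of C*-algebras}, arXiv:2303.01929.

\bibitem{blackadar} B. Blackadar, \emph{Traces on simple AF C*-algebras}, J. Funct. Anal. 38 (1980).

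\bibitem{BK} E. Blanchard and E. Kirchberg, \emph{Non-simple purely infinite C*-algebras: the Hausdorff case}, J. Funct. Anal. 207 (2004).

\bibitem{BE} O. Bratteli and G. A. Elliott, \emph{Structure spaces of approximately finite-dimensional C*-algebras, II}, J. Funct. Anal. 30 (1978).

\bibitem{BC} N. P. Brown and A. Ciuperca, \emph{Isomorphism of Hilbert modules over stably finite C*-algebras}, J. Funct. Anal. 257 (2009).

\bibitem{cantier} L. Cantier, \emph{Tracially reflexive C*-algebras}, arXiv:2605.22683.

\bibitem{CE} A. Ciuperca and G. A. Elliott, \emph{A remark on invariants for C*-algebras of stable rank one}, Int. Math. Res. Not. (2008).

\bibitem{CES} A. Ciuperca, G. A. Elliott, and L. Santiago, \emph{On inductive limits of type I C*-algebras with one-dimensional spectrum}, Int. Math. Res. Not. (2011). Numbering as in arXiv:1004.0262.

\bibitem{dixmier} J. Dixmier, \emph{C*-algebras}, North-Holland, 1977.

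\bibitem{ERS} G. A. Elliott, L. Robert, and L. Santiago, \emph{The cone of lower semicontinuous traces on a C*-algebra}, Amer. J. Math. 133 (2011).

\bibitem{fell} J. M. G. Fell, \emph{A Hausdorff topology for the closed subsets of a locally compact non-Hausdorff space}, Proc. Amer. Math. Soc. 13 (1962).

\bibitem{HK} H. Harnisch and E. Kirchberg, \emph{The inverse problem for primitive ideal spaces}, preprint (2005), arXiv:2401.05917.

\bibitem{keimel} K. Keimel, \emph{Topological cones: functional analysis in a $T_0$-setting}, Semigroup Forum 77 (2008).

\bibitem{keimelSS} K. Keimel, \emph{Locally convex cones and the Schr\"oder--Simpson theorem}, Quaest. Math. 35 (2012).

\bibitem{kirchberg} E. Kirchberg, \emph{Extensions of amenable C*-algebras with given spectrum}, lecture abstract (2011).

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Purely infinite C*-algebras: ideal-preserving zero homotopies}, Geom. Funct. Anal. 15 (2005).

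\bibitem{kuratowski} C. Kuratowski, \emph{Sur une caract\'erisation des alephs}, Fund. Math. 38 (1951).

\bibitem{LL} A. J. Lazar and J. Lindenstrauss, \emph{Banach spaces whose duals are $L_1$ spaces and their representing matrices}, Acta Math. 126 (1971).

\bibitem{MR} M. Moodie and L. Robert, \emph{Cones of traces arising from AF C*-algebras}, Doc. Math. 28 (2023), 1279--1321. Numbering as in the 2020 preprint, arXiv:2009.09033.

\bibitem{openai} OpenAI, \emph{The trace cone classifies Razak--Jacelon stabilizations}, preprint (September 2026), \url{github.com/openai/math}.

\bibitem{robert} L. Robert, \emph{On the comparison of positive elements of a C*-algebra by lower semicontinuous traces}, Indiana Univ. Math. J. 58 (2009).

\bibitem{RTW} P. R\r{u}\v{z}i\v{c}ka, J. T\r{u}ma, and F. Wehrung, \emph{Distributive congruence lattices of congruence-permutable algebras}, J. Algebra 311 (2007).

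\bibitem{STW} C. Schafhauser, A. Tikuisis, and S. White, \emph{Nuclear C*-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{wehrung} F. Wehrung, \emph{Injective positively ordered monoids I}, J. Pure Appl. Algebra 83 (1992).

\bibitem{wehrung98} F. Wehrung, \emph{Non-measurability properties of interpolation vector spaces}, Israel J. Math. 103 (1998).

\end{thebibliography}

\end{document}
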